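# Mean-field behavior for nearest-neighbor percolation in $d>9$ by a ladder expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the infrared bound for nearest-neighbor bond percolation on $\mathbb Z^d$, which Fitzner and van der Hofstad obtained for $d\ge 11$ by a computer-assisted method. Our proof needs no computer and holds for all $d\ge 10$. Its main steps are (a) to expand the two-point function by exploring the branches of a cluster one at a time; (b) to bound the higher coefficients by plain ladder diagrams; and (c) to close a bootstrap argument for a single function. The only numerical input is the number of closed walks of lengths $2,4,6,8$ and $10$ in $\mathbb Z^{10}$.

## 1 Introduction

### 1.1 Motivation

Percolation on $\mathbb Z^d$ is expected to have mean-field critical exponents when $d>6$. Hara and Slade [13] proved this for the nearest-neighbor model in large dimensions, by adapting the lace expansion of Brydges and Spencer [6]. In unpublished computations they reached $d\ge19$. Fitzner and van der Hofstad [9] lowered the threshold to $d\ge 11$. Their proof uses a non-backtracking lace expansion, about a hundred cases of building blocks for its diagrams, the analysis of a companion paper [10], and three Mathematica notebooks involving 112 random walk integrals.

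To our knowledge, this has remained the only proof in that range, and the dimensions $7\le d\le 10$ are listed as open in [4]. The recent alternatives to the lace expansion in [7, 8] also need a small parameter, such as the inverse range of a spread-out model. Blanc-Renaudie [4] reduces mean-field behavior in a given dimension $d>6$ to a finite computation, which he does not carry out.

In this paper we reprove the main theorem of [9] from first principles. Three observations make the proof short.

1. The Simon–Lieb inequality can be turned into an identity, and this identity can be iterated. The resulting expansion involves no pivotal bonds or double connections. Its $N$th coefficient, for $N\ge2$, is bounded by *one* diagram, a ladder.
2. When displacement is measured along the middle of the ladder, the increments are orthogonal. The second moment of the ladder therefore costs a factor $N$ instead of $N^2$.
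3. All random walk quantities that arise, for all $d\ge10$ and all endpoints, are bounded by two series in the return probabilities of $\mathbb Z^{10}$. The tails of these series are bounded by telescoping sums.

### 1.2 Model

Under $\mathbb P=\mathbb P_p$, the nearest-neighbor bonds of $\mathbb Z^d$ are independently occupied with probability $p$. We write $x\leftrightarrow y$ if an occupied path joins $x$ and $y$, and $\mathscr C(x)=\{y: x\leftrightarrow y\}$. The two-point function, susceptibility and critical value are
$$\tau_p(x)=\mathbb P_p(0\leftrightarrow x),\qquad \chi(p)=\sum_x\tau_p(x),\qquad p_c=\sup\{p:\chi(p)<\infty\}.$$

We write $\hat g(k)=\sum_xg(x)e^{ik\cdot x}$, and $\int$ denotes integration over $k\in[-\pi,\pi]^d$ against $dk/(2\pi)^d$. Convolution is denoted by $\star$ and the Euclidean norm by $|\cdot|$. Let $D(x)=\frac1{2d}\mathbf 1_{\{|x|=1\}}$, so that $\hat D(k)=\frac1d\sum_j\cos k_j$. A function on $\mathbb Z^d$ is *symmetric* if it is invariant under permutations and sign changes of the coordinates.

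The proof of our theorem uses two classical results on percolation.

* **The BK inequality** ([3], [11, Section 2.3]). The probability that several connections, each possibly restricted to a given set of vertices, occur along bond-disjoint paths is at most the product of their probabilities.
* **Exponential decay** ([12], [11, Theorem 6.1]). If $\chi(p)<\infty$, then the probability that $0$ is connected to the boundary of $[-n,n]^d$ decays exponentially in $n$.

By finite-volume approximation, the second result also shows that $p\mapsto\tau_p(x)$ is continuous on $[0,p_c)$.

### 1.3 Results

**Theorem 1.1 (Infrared bound).** *Let $d\ge10$. For all $p\le p_c$,*
$$\Big|\frac1{\hat\tau_p(k)}-\frac1{\chi(p)}-2dp\,[1-\hat D(k)]\Big|\le\frac17\,[1-\hat D(k)].\tag{1.1}$$
*Consequently,*
$$\hat\tau_p(k)\le\frac{7/5}{\chi(p)^{-1}+2dp\,[1-\hat D(k)]}\le\frac{14/5}{1-\hat D(k)}.\tag{1.2}$$

At $p=p_c$ we take $k\ne0$ and $\hat\tau_{p_c}(k)=\lim_{p\uparrow p_c}\hat\tau_p(k)$. We show that this limit exists and is the $L^2$ Fourier transform of $\tau_{p_c}$.

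Theorem 1.1 contains [9, Theorem 1.1], with $A_1(d)=7/5$ and $A_2(d)=14/5$. We do not pursue the sharp numerical bounds on $p_c$ or the $x$-space asymptotics that are also given in [9].

Since $\int[1-\hat D]^{-3}<\infty$ for $d>6$, the bound (1.2) and monotone convergence give the triangle condition $\tau_{p_c}^{\star3}(0)<\infty$. By [1, 2], this condition implies that the exponents of the susceptibility, percolation probability and critical cluster size take their mean-field values.

**Corollary 1.2 (Triangle condition and critical exponents).** *For $d\ge10$, the triangle condition holds, and $\gamma=\beta=1$, $\delta=2$.*

## 2 Overview of the proof

### 2.1 Philosophy of the proof

Unless stated otherwise, $p<p_c$ and we drop the subscript $p$. Put $z=2dp$ and $\tau_1=\tau-\delta_0$. Splitting off the first bond of a path gives
$$0\le\tau_1\le z\,D\star\tau,\qquad \tau_1(0)=0.\tag{2.1}$$

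As observed in [1], $\hat\tau$ is positive. Indeed, for finitely supported $h$,
$$\sum_{x,y}h(x)\overline{h(y)}\,\tau(x-y)=\mathbb E\sum_{\text{clusters }\mathscr C}\Big|\sum_{x\in\mathscr C}h(x)\Big|^2\ge(1-p)^{2d}\sum_x|h(x)|^2,$$
where we kept only the one-point clusters. Thus $\hat\tau\ge(1-p)^{2d}$. We may therefore define symmetric functions $J$ and $\Pi$ by
$$\hat\tau=\frac1{1-\hat J},\qquad J=zD+\Pi.\tag{2.2}$$
For the Green's function of simple random walk, $\Pi$ would vanish. To measure its size, let $\Pi^\pm$ be its positive and negative parts, and put
$$\Lambda^\pm=\sum_x|x|^2\,\Pi^\pm(x),\qquad f(p)=\max\{\Lambda^+,\Lambda^-\}.$$

**Lemma 2.1 (Continuity).** *The function $f$ is finite and continuous on $[0,p_c)$, and $f(0)=0$.*

*Proof.* Fix $p'<p_c$. For $p\le p'$ we have $\tau_p\le\tau_{p'}$, which decays exponentially. Hence $\hat\tau_p(k)$ and all its $k$-derivatives are jointly continuous in $p\le p'$ and $k$. Since $\hat\tau_p\ge(1-p')^{2d}$, the same holds for $\hat J_p$. So $J_p(x)$ is continuous in $p$, and decays faster than any power of $|x|$, uniformly in $p\le p'$. Finally, $J_0=0$. ∎

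We prove that $f(p)\le1/7$ implies $f(p)\le0.136<1/7$. This takes three steps.

### 2.2 Part (a): The expansion

**Proposition 2.2 (Expansion).** *Let $\pi_N\ge0$, $N\ge0$, be the functions defined in (3.6). If $\sum_N\sum_x\pi_N(x)<\infty$, then $J=\sum_{N\ge0}(-1)^N\pi_N$.*

### 2.3 Part (b): Bounds on the coefficients

The coefficients are bounded in terms of four simple diagrams. The first two are the triangles
$$T_0=(\tau^{\star2}\star\tau_1)(0),\qquad T_1=\sup_{y\ne0}\,(\tau^{\star2}\star\tau_1)(y).$$
The other two are the weighted bubbles $\bar W=\sup_yW(y)$ and $X$, where
$$W(y)=\sum_{a-b=y}\Big|\frac{a+b}2\Big|^2\tau(a)\tau(b),\qquad X=\frac{p^2}2\sum_{e\ne e'}\sum_x|x|^2\,\tau(x-e)\tau(x-e').$$
Here and below, $e$ and $e'$ range over the $2d$ neighbors of the origin.

**Proposition 2.3 (Diagrammatic bounds).** *Suppose that $T_1<1$, and put $\sigma_{\rm o}=T_0/(1-T_1^2)$ and $\sigma_{\rm e}=1+T_1\sigma_{\rm o}$. Then*
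$$\Lambda^+\le\bar W\sigma_{\rm e}\sigma_{\rm o},\qquad\Lambda^-\le X+\tfrac12\bar W\,(\sigma_{\rm e}^2+\sigma_{\rm o}^2-1).$$

### 2.4 Part (c): The bootstrap

**Proposition 2.4 (Bounds on simple diagrams).** *If $d\ge10$ and $f(p)\le1/7$, then*
$$T_0\le0.4,\qquad T_1\le0.28,\qquad\bar W\le0.26,\qquad X\le0.077.$$

The function $f$ controls $\hat\tau$ through a standard inequality. For symmetric $g\ge0$,
$$\sum_xg(x)[1-\cos(k\cdot x)]=\sum_xg(x)\Big[1-\prod_j\cos(k_jx_j)\Big]\le[1-\hat D(k)]\sum_x|x|^2g(x).$$
Here we used $1-\prod_jc_j\le\sum_j(1-c_j)$ for $c_j\in[-1,1]$, and $1-\cos(nt)\le n^2(1-\cos t)$ for integer $n$. Applying this to $g=\Pi^\pm$ in (2.2) gives
$$\Big|\frac1{\hat\tau(k)}-\frac1\chi-z[1-\hat D(k)]\Big|\le f(p)\,[1-\hat D(k)].\tag{2.3}$$

*Proof of Theorem 1.1.* Suppose that $f(p)\le1/7$. Proposition 2.4 gives $\sigma_{\rm o}\le0.435$ and $\sigma_{\rm e}\le1.122$. By Proposition 2.3,
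$$\Lambda^+\le0.26\cdot1.122\cdot0.435<0.127,\qquad\Lambda^-\le0.077+0.13\,(1.122^2+0.435^2-1)<0.136.$$
Thus $f$ takes no value in $(0.136,1/7]$. By Lemma 2.1, $f\le0.136$ on all of $[0,p_c)$, and (2.3) gives (1.1) for $p<p_c$.

Let $\Phi=\chi^{-1}+z[1-\hat D]$. Summing (2.1) gives $\chi^{-1}\ge1-z$. As $1-\hat D\le2$, it follows that $\Phi\ge\frac12[1-\hat D]$ when $z\le1$, and this is trivial when $z>1$. Hence (1.1) gives $1/\hat\tau\ge\frac57\Phi$, and (1.2) follows.

Finally, let $p\uparrow p_c$. Then $\tau_p(x)\uparrow\tau_{p_c}(x)$, since $\tau_p(x)$ is a supremum of continuous increasing functions of $p$. By (1.2) and Parseval's identity, the convergence also holds in $\ell^2$. Moreover, $|\nabla\hat\tau_p|=\hat\tau_p^2|\nabla\hat J_p|\le(z+\frac27)\hat\tau_p^2$ is uniformly bounded on compact sets not containing $k=0$. So $\hat\tau_p$ converges uniformly on such sets, and (1.1) and (1.2) pass to the limit. ∎

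### 2.5 Relations to the literature

**The expansion.** Expanding a restricted two-point function by repeated inclusion-exclusion is the idea of Hara and Slade [13]. They cut a connection at a pivotal bond, as do Fitzner and van der Hofstad [9]. We cut it where it enters the forbidden set. Conditioning on a cluster, and the tree-graph argument in Lemma 3.2, are from Aizenman and Newman [1].

Lemma 3.1 is an exact form of the inequality of Hammersley [12], also known as the Simon–Lieb inequality. The closest statements that we know are the reversed inequalities of Duminil-Copin and Panis [8] and of Panis and Schapira [16]. Exploring branches in succession is familiar from comparisons with branching processes, and a similar exploration from entry sites is used for a different purpose in [18]. We have not seen it iterated into an expansion.

**The analysis.** The bootstrap argument is as in Slade [17]. The direct use of the convolution inverse of the two-point function appears in [5] and, for percolation models, in [15]. The cosine inequality in Section 2.4 is also used in [10]. Averaging an endpoint over the lattice symmetries before applying Cauchy–Schwarz, as in Section 5.2, is a device of Hara and Slade [14]. A symmetry factor $\frac12$ like those in Section 4 is used for double connections in [9]. We prove all of these ingredients in the form needed here.

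**Organization of this paper.** Sections 3, 4 and 5 prove Propositions 2.2, 2.3 and 2.4, respectively.

## 3 The expansion

### 3.1 Notation

Fix a total order on $\mathbb Z^d$. A *state* is a pair $(v,A)$ with $A\subset\mathbb Z^d$ finite and $v\notin A$. Let $\mathscr C^A(v)$ be the set of vertices joined to $v$ by an occupied path with no vertex in $A$, and let $\tau^A(v,y)=\mathbb P(y\in\mathscr C^A(v))$.

Fix a state $(v,A)$ and write $K=\mathscr C^A(v)$. An *exit* is a vertex outside $K$ that is joined to $K$ by an occupied bond. Every exit lies in $A$. For an exit $a$, put
$$B_a=K\cup\bigcup_{\text{exits }a'<a}\mathscr C^K(a').$$
We call $a$ a *root* if $a\notin B_a$.

The *branches* $\mathscr C^K(a)$ of the exits cover $\mathscr C(v)\setminus K$, and any two of them are equal or disjoint. Each branch contains exactly one root, namely its smallest exit. This gives the partition
$$\mathscr C(v)=K\ \sqcup\bigsqcup_{\text{roots }a}\mathscr C^K(a).\tag{3.1}$$
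All these sets are a.s. finite. We define a nonnegative kernel on the countable set of states by
$$Q(v,A;a,B)=\mathbb P(a\text{ is a root},\ B_a=B).$$

### 3.2 An identity for restricted two-point functions

**Lemma 3.1 (Branch decomposition).** *For every state $(v,A)$ and every $y$,*
$$\tau(y-v)=\tau^A(v,y)+\sum_{a,B}Q(v,A;a,B)\,\tau^B(a,y).\tag{3.2}$$

*Proof.* The event $\{a\text{ is a root},\,B_a=B\}$ depends only on the bonds with at least one endpoint in $B$. Indeed, when it occurs, changing the other bonds alters neither $K$, nor the set of exits, nor the branches of the exits $a'<a$.

On this event, $\mathscr C^K(a)$ is disjoint from $B$ and $K\subseteq B$, so that $\mathscr C^K(a)=\mathscr C^B(a)$. The set $\mathscr C^B(a)$ depends only on the bonds with no endpoint in $B$. By independence,
$$\mathbb P\big(a\text{ is a root},\ B_a=B,\ y\in\mathscr C^K(a)\big)=Q(v,A;a,B)\,\tau^B(a,y).\tag{3.3}$$
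Sum over $a$ and $B$, and use (3.1). ∎

**Lemma 3.2 (Bounds on the kernel).** *For every state $(v,A)$ and all $a,b$,*
$$\sum_BQ(v,A;a,B)\le\mathbf 1_{\{a\in A\}}\,\tau(a-v),\tag{3.4}$$
$$\sum_BQ(v,A;a,B)\,\mathbf 1_{\{b\in B\}}\le\mathbf 1_{\{a\in A\}}\sum_w\tau^A(v,w)\,\tau_1(a-w)\,\tau(b-w).\tag{3.5}$$

*Proof.* A root lies in $A$ and is connected to $v$, which gives (3.4).

Suppose that $a$ is a root and $b\in B_a$. Choose an occupied self-avoiding path $\omega$ from $v$ to $a$ whose vertices other than $a$ lie in $K$. There is also an occupied path from $b$ to $v$ inside $B_a$. Follow it until it first meets $\omega$, at $w$ say. Since $a\notin B_a$, we have $w\ne a$.

We have found three bond-disjoint occupied paths: from $v$ to $w$ avoiding $A$, from $w$ to $a$, and from $w$ to $b$. A union bound over $w\neq a$ and the BK inequality give (3.5). ∎

### 3.3 Completion of the expansion

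Let $A_*$ be the set of neighbors of the origin. For the state $(0,A_*)$ we have $K=\{0\}$ and $\tau^{A_*}(0,y)=\delta_0(y)$. Writing $Q^n$ for the $n$th power of the kernel $Q$, we define
$$\pi_N(x)=\sum_BQ^{N+1}(0,A_*;x,B),\qquad N\ge0.\tag{3.6}$$

*Proof of Proposition 2.2.* Solve (3.2) for $\tau^A(v,y)$, and substitute the result into itself repeatedly, starting from the state $(0,A_*)$. For every $M\geq 0$ this gives
$$\delta_0(y)=\tau(y)-\sum_{N=0}^{M-1}(-1)^N(\pi_N\star\tau)(y)-(-1)^M\sum_{x,B}Q^{M+1}(0,A_*;x,B)\,\tau^B(x,y).$$
The last sum is at most $\sum_x\pi_M(x)$, which tends to zero. Hence $\tau=\delta_0+\sum_N(-1)^N\pi_N\star\tau$. Take Fourier transforms and compare with (2.2). ∎

## 4 Diagrammatic bounds

In this section, exits, roots and the sets $B_e$ refer to the state $(0,A_*)$.

### 4.1 Diagrammatic bounds for $N=0$ and $N=1$

We have $\pi_0(x)=\mathbb P(x\text{ is a root})$, while $zD(x)=\mathbb P(x\text{ is an exit})$. Therefore
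$$\rho:=(zD-\pi_0)+\pi_1$$
is a sum of two nonnegative functions.

**Lemma 4.1 (The first two coefficients).** *The function $\rho$ is summable, and $\sum_x|x|^2\rho(x)\le X$.*

*Proof.* We claim that
$$\rho(x)\le\sum_e\mathbb P(e\text{ is an exit},\ x\in B_e)\,\tau(x-e).\tag{4.1}$$
Indeed, by (3.4), the terms with $e\ne x$ bound $\pi_1(x)$. The term with $e=x$, present when $|x|=1$, equals $zD(x)-\pi_0(x)$. Summability follows from (4.1).

For $x\ne0$, the event in (4.1) requires some $e'<e$ such that the bonds $\{0,e\}$ and $\{0,e'\}$ are occupied and $x\in\mathscr C^{\{0\}}(e')$. These three conditions are independent, so
$$\rho(x)\le p^2\sum_{e'<e}\tau(x-e')\tau(x-e).$$
Multiply by $|x|^2$ and sum over $x$. ∎

### 4.2 Diagrammatic bounds for $N\ge2$

The *ladder* with $N$ faces is
$$L_N(x)=\sum\ \prod_{i=1}^N\tau(u_i-u_{i-1})\,\tau(v_i-v_{i-1})\prod_{i=1}^{N-1}\tau_1(u_i-v_i).$$
Here $u_0=v_0=0$ and $u_N=v_N=x$, and the sum is over $u_i,v_i\in\mathbb Z^d$ for $1\le i\le N-1$.

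**Lemma 4.2 (Ladder bound).** *For $N\ge2$, we have $\pi_N\le\frac12L_N$.*

*Proof.* With $x_N=x$, and summing over all other variables,
$$\pi_N(x)=\sum Q(0,A_*;x_0,A_0)\prod_{i=1}^NQ(x_{i-1},A_{i-1};x_i,A_i).$$
We sum over $A_N$ using (3.4), and then over $A_{N-1},\dots,A_1$ in turn using (3.5). The sum over $A_i$ produces the indicator of $x_i\in A_{i-1}$, which is the one needed for the next sum. For $i\ge2$ we bound $\tau^{A_{i-1}}(x_{i-1},w_i)$ by $\tau(w_i-x_{i-1})$. With $w_N=x_N=x$, the result is
$$\pi_N(x)\le\sum F(x_1,w_1)\prod_{i=1}^{N-1}\tau_1(x_i-w_i)\,\tau(x_{i+1}-w_i)\,\tau(w_{i+1}-x_i),\tag{4.2}$$
where the sum is over $x_i,w_i$ for $1\le i\le N-1$, and
$$F(u,w)=\sum_{e,B}Q(0,A_*;e,B)\,\mathbf 1_{\{u\in B\}}\,\tau^B(e,w).$$

Order the pieces of the partition (3.1) of $\mathscr C(0)$ by their roots, with $\{0\}$ first. By (3.3), $F(u,w)$ is the probability that $u,w\in\mathscr C(0)$ and that the piece containing $u$ comes strictly before the piece containing $w$. This event and the corresponding event for $(w,u)$ are disjoint. On either of them, $u$ and $w$ are joined to $0$ by bond-disjoint paths. By the BK inequality,
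$$F(u,w)+F(w,u)\le\tau(u)\tau(w).$$

The product in (4.2) is unchanged when $x_i$ and $w_i$ are exchanged for all $i$ simultaneously. We may therefore replace $F(x_1,w_1)$ in (4.2) by $\frac12\tau(x_1)\tau(w_1)$. Setting $(u_i,v_i)=(x_i,w_i)$ for odd $i$ and $(u_i,v_i)=(w_i,x_i)$ for even $i$ gives $\frac12L_N(x)$. ∎

**Lemma 4.3 (Summing the ladder).** *Let $s_0=1$ and $s_n=T_0T_1^{n-1}$ for $n\ge1$. Then*
$$\sum_xL_N(x)\le\tau^{\star2}(0)\,s_{N-1},\qquad\sum_x|x|^2L_N(x)\le\bar W\sum_{j=1}^Ns_{j-1}s_{N-j}.$$

*Proof.* With $y_0=0$, we have
$$\sum_{y_1,\dots,y_n}\ \prod_{i=1}^n\tau^{\star2}(y_i-y_{i-1})\,\tau_1(y_i)\le s_n.\tag{4.3}$$
Indeed, only nonzero $y_1,\dots,y_n$ contribute. So each of the sums over $y_n,\dots,y_2$ gives a factor of at most $T_1$, and the sum over $y_1$ gives $T_0$.

In the ladder, fix the rungs $y_i=u_i-v_i$, where $y_0=y_N=0$. Put $a_i=u_i-u_{i-1}$ and $b_i=v_i-v_{i-1}$. Once $x$ is summed over, the pairs $(a_i,b_i)$ range independently over the solutions of $a_i-b_i=y_i-y_{i-1}$, with weight $\tau(a_i)\tau(b_i)$. The $i$th pair has total weight $\tau^{\star2}(y_i-y_{i-1})$. The first bound now follows from (4.3) and $\tau^{\star2}(y_{N-1})\le\tau^{\star2}(0)$.

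For the second bound, write $x=\sum_im_i$ with $m_i=(a_i+b_i)/2$. For each single $i$, the map $(a_i,b_i)\mapsto(-b_i,-a_i)$ preserves both the constraint and the weight, and it changes the sign of $m_i$. Hence all cross terms in $|x|^2=\sum_{i,j}m_i\cdot m_j$ vanish, and
$$\sum_x|x|^2L_N(x)=\sum_{j=1}^N\ \sum_{y_1,\dots,y_{N-1}}W(y_j-y_{j-1})\prod_{\substack{1\le i\le N\\ i\ne j}}\tau^{\star2}(y_i-y_{i-1})\prod_{i=1}^{N-1}\tau_1(y_i).$$
After we bound $W$ by $\bar W$, the inner sum factorizes into two sums of the form (4.3), of lengths $j-1$ and $N-j$. ∎

### 4.3 Summary of the bounds

*Proof of Proposition 2.3.* Since $T_1<1$, Lemmas 4.1–4.3 show that $\sum_{N,x}\pi_N(x)<\infty$. By Proposition 2.2,
$$\Pi=(\pi_2+\pi_4+\cdots)-(\rho+\pi_3+\pi_5+\cdots).$$
The first bracket bounds $\Pi^+$ and the second bounds $\Pi^-$. Note that $\sum_{n\text{ even}}s_n=\sigma_{\rm e}$ and $\sum_{n\text{ odd}}s_n=\sigma_{\rm o}$. The same lemmas therefore give
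$$\Lambda^+\le\tfrac12\bar W\sum_{m+n\text{ odd}}s_ms_n=\bar W\sigma_{\rm e}\sigma_{\rm o},$$
$$\Lambda^-\le X+\tfrac12\bar W\sum_{\substack{m+n\text{ even}\\ m+n\ge2}}s_ms_n=X+\tfrac12\bar W(\sigma_{\rm e}^2+\sigma_{\rm o}^2-1).\qquad∎$$

## 5 Bounds on simple diagrams

Throughout this section, $d\ge10$. For $y\ne0$, let $D_y$ be the uniform probability distribution on the orbit of $y$ under permutations and sign changes of the coordinates. In particular, $D_e=D$. Let $C=\sum_{n\ge0}D^{\star n}$ be the Green's function of simple random walk.

### 5.1 Simple random walk computations

**Lemma 5.1 (Random walk bounds).** *For every $y\ne0$,*
$$(D_y^{\star2}\star C^{\star2})(0)\le0.0881,\qquad(D_y^{\star2}\star C^{\star3})(0)\le0.176.$$
*Moreover, $(D^{\star2}\star C^{\star2})(0)\le\frac1{2d}+0.0381$.*

*Proof.* Let $r_n$ be the probability that simple random walk on $\mathbb Z^{10}$ is at its starting point after $n$ steps.

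**Reduction to dimension ten.** The orbit of $y$ spans $\mathbb R^d$, so it contains ten linearly independent vectors. Let $\mu$ be uniform on these vectors and their negatives. A walk with step distribution $\mu$ is a copy of simple random walk on $\mathbb Z^{10}$, so $\int\hat\mu^n=r_n$.

Now $D_y$ is the average of the images of $\mu$ under the lattice symmetries. By convexity, $\int\hat D_y^n\le r_n$ for even $n$. Hölder's inequality then gives, for even $n\ge2$,
$$(D_y^{\star2}\star D^{\star(n-2)})(0)=\int\hat D_y^2\,\hat D^{n-2}\le r_n.$$
For odd $n$, the left side vanishes by parity. Expanding $C^{\star j}$ in powers of $D$, we obtain
$$(D_y^{\star2}\star C^{\star j})(0)\le\sum_{n\ge2\text{ even}}c_j(n)\,r_n,\qquad c_2(n)=n-1,\quad c_3(n)=\binom n2.\tag{5.1}$$

**The tail.** In this step only, take $d=10$. Then $-\Delta\hat D=\hat D$, and Cauchy–Schwarz gives $|\nabla\hat D|^2=\frac1{100}\sum_j\sin^2k_j\le\frac1{10}(1-\hat D^2)$. Integrating by parts, for even $n$,
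$$r_{n+2}=-\int\hat D^{n+1}\Delta\hat D=(n+1)\int\hat D^n|\nabla\hat D|^2\le\frac{n+1}{10}(r_n-r_{n+2}).$$
That is, $(n+11)r_{n+2}\le(n+1)r_n$. The polynomials
$$h_2(n)=\frac{2n-1}{12},\qquad h_3(n)=\frac{3n^2+2n+2}{24}$$
satisfy $c_j(n)=(n+9)h_j(n)-(n+1)h_j(n+2)$. Hence
$$c_j(n)r_n\le(n+9)h_j(n)r_n-(n+11)h_j(n+2)r_{n+2}.$$
The right side telescopes, so the terms with $n\ge10$ in (5.1) sum to at most $19h_j(10)r_{10}$. This is at most $30.1\,r_{10}$ for $j=2$, and at most $255\,r_{10}$ for $j=3$.

**The first five terms.** Counting closed walks by the number of steps in each coordinate gives
$$r_{2m}=20^{-2m}\binom{2m}m\alpha_m,\qquad \alpha_m=\sum_{m_1+\dots+m_{10}=m}\Big(\frac{m!}{m_1!\cdots m_{10}!}\Big)^2.$$
Grouping the terms according to the partitions of $m$, we find:

| $m$ | $\alpha_m$ | $r_{2m}\le$ |
|---|---|---|
| 1 | $10$ | $0.05$ |
| 2 | $10+4\cdot45=190$ | $0.007125$ |
| 3 | $10+9\cdot90+36\cdot120=5140$ | $0.001607$ |
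| 4 | $10+16\cdot90+36\cdot45+144\cdot360+576\cdot210=175870$ | $0.000481$ |
| 5 | $10+(25+100)\cdot90+(400+900)\cdot360+3600\cdot840+14400\cdot252=7132060$ | $0.000176$ |

The two series in (5.1) are thus at most
$$r_2+3r_4+5r_6+7r_8+30.1\,r_{10}\le0.0881,\qquad r_2+6r_4+15r_6+28r_8+255\,r_{10}\le0.176.$$
For the last claim, use the exact value $D^{\star2}(0)=\frac1{2d}$ in place of $r_2=0.05$. ∎

### 5.2 The triangles

We now begin the proof of Proposition 2.4, and assume that $f(p)\le1/7$. Put $\bar z=\max\{z,1\}$. We claim that, for $j=2,3$ and $y\ne0$,
$$\bar z^{\,j}\,(D_y^{\star2}\star\tau^{\star j})(0)\le(7/6)^j\,(D_y^{\star2}\star C^{\star j})(0).\tag{5.2}$$
If $z\le1$, then $\tau\le C$ by a union bound over paths, and (5.2) follows.

If $z>1$, then (2.3) gives $1/\hat\tau\ge(z-\frac17)[1-\hat D]\ge\frac67z[1-\hat D]$. The left side of (5.2) is then at most $(7/6)^j\int\hat D_y^2[1-\hat D]^{-j}$. Fatou's lemma, applied to $\hat D_y^2[1-t\hat D]^{-j}$ as $t\uparrow1$, bounds this by the right side of (5.2).

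Define
$$\ell_j=\sup_{x,y\ne0}(D_x\star\tau^{\star j})(y)=\sup_{x,y\ne0}\int\hat D_x\hat D_y\,\hat\tau^j,$$
where the equality holds by symmetry. Since $\hat\tau\ge0$, Cauchy–Schwarz shows that the supremum may be restricted to $x=y$. By (5.2) and Lemma 5.1,
$$\bar z^2\ell_2\le\tfrac{49}{36}\cdot0.0881\le0.12,\qquad\bar z^3\ell_3\le\tfrac{343}{216}\cdot0.176\le0.28.\tag{5.3}$$
Since $\tau^{\star2}(0)\ge1$, the last claim of Lemma 5.1 similarly gives
$$\bar z^2\sum_{y\ne0}D^{\star2}(y)\,\tau^{\star2}(y)\le\frac{49}{36}\Big(\frac1{2d}+0.0381\Big)-\frac1{2d}\le0.07.\tag{5.4}$$

By (2.1) and (5.3), we have $T_1\le z\ell_3\le0.28$. For $T_0$, we use $\tau^{\star2}=\delta_0+(\delta_0+\tau)\star\tau_1$ and (2.1) to get
$$T_0=\big((\delta_0+\tau)\star\tau_1\star\tau_1\big)(0)\le z^2(\ell_2+\ell_3)\le0.4.$$

### 5.3 The weighted bubbles

We express $W$ through the triangle
$$Z(y)=\sum_x|x|^2J(x)\,\tau^{\star3}(y-x).$$

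**Bounds on $Z$.** We have $|x|^2J(x)\le zD(x)+|x|^2\Pi^+(x)$. The right side is nonnegative, symmetric and zero at the origin. It is therefore a nonnegative combination of the distributions $D_x$, $x\neq0$, and its total mass is at most $z+\frac17\le\frac87\bar z$. By (5.3),
$$\bar z^2Z(y)\le\tfrac87\bar z^3\ell_3\le0.32\qquad(y\ne0).\tag{5.5}$$
Next, (2.1) and $\tau\le\tau^{\star2}$ give
$$\tau^{\star3}-\delta_0=\tau_1\star(\delta_0+\tau+\tau^{\star2})\le zD\star(2\tau^{\star2}+\tau^{\star3}).$$
So $\tau^{\star3}(x)\le z(2\ell_2+\ell_3)$ for $x\ne0$, and
$$Z(0)\le\tfrac87\bar z^2(2\ell_2+\ell_3)\le\tfrac87\cdot0.52\le0.6.\tag{5.6}$$

**Two identities.** Let $G=|\nabla\hat\tau|^2$. Since $\hat Z=-\hat\tau^3\Delta\hat J$, differentiating (2.2) twice gives $-\hat\tau\Delta\hat\tau=\hat Z-2G$. Expanding $|a+b|^2$ in the definition of $W$, we find
$$\hat W=\tfrac12(-\hat\tau\Delta\hat\tau+G)=\tfrac12(\hat Z-G).\tag{5.7}$$
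The Fourier transform of $|y|^2\tau^{\star2}(y)$ is $-\Delta(\hat\tau^2)=2\hat Z-6G$. Eliminating $G$ yields
$$W(y)=\tfrac13Z(y)+\tfrac1{12}|y|^2\tau^{\star2}(y).\tag{5.8}$$

**Bound on $\bar W$.** Taking $y=0$ in (5.8) and integrating (5.7), we get $W(0)=\int G=\frac13Z(0)\le0.2$. For $y\ne0$, Fourier inversion of (5.7), together with $G\ge0$ and (5.5), gives
$$W(y)\le\tfrac12Z(y)+\tfrac12\int G\le0.16+0.1.$$
Hence $\bar W\le0.26$.

**Bound on $X$.** Fix $e\ne e'$ and let $y=e-e'$, so that $|y|^2\ge2$. With $a=x-e'$ and $b=x-e$, we have
$$a-b=y,\qquad x=\frac{a+b}2+\frac{e+e'}2,\qquad\Big|\frac{e+e'}2\Big|^2=1-\frac{|y|^2}4.$$
As in Lemma 4.3, the cross term in $|x|^2$ vanishes on summation. Using (5.8),
$$\sum_x|x|^2\tau(x-e)\tau(x-e')=W(y)+\Big(1-\frac{|y|^2}4\Big)\tau^{\star2}(y)\le\tfrac13Z(y)+\tfrac23\tau^{\star2}(y).$$
Summing over $e\ne e'$ and applying (5.4) and (5.5), we conclude that
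$$X\le\frac{z^2}6\sum_{y\ne0}D^{\star2}(y)\big[Z(y)+2\tau^{\star2}(y)\big]\le\frac{0.32+2\cdot0.07}6\le0.077.$$
This completes the proof of Proposition 2.4, and hence of Theorem 1.1. ∎
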